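\documentclass{amsart}
\usepackage{amssymb,latexsym,amsfonts}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\bk}{\overline{\kappa}}

\begin{document}
\title[Convergence of the Yang-Mills-Higgs flow]{Convergence of the Yang-Mills-Higgs flow in the presence of bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that the Yang-Mills-Higgs flow on a Higgs bundle, or on a reflexive Higgs sheaf, over a compact K\"ahler manifold has finite length. With no passage to a subsequence and no gauge transformation, it converges in $L^{2}$ on the whole manifold, and smoothly outside a fixed closed set of codimension four, to the double dual of the graded Harder-Narasimhan-Seshadri sheaf. The energy approaches its limit at the optimal rate $t^{-2}$. The main step is a \L ojasiewicz inequality with exponent $3/4$ whose constant is not affected by bubbling.
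\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq2$ and volume one, and let $(E,H_{0})$ be a Hermitian vector bundle of rank $r$. A Higgs pair $(A,\phi)$ consists of an integrable unitary connection $A$ and a form $\phi\in\Omega^{1,0}(End(E))$ with $\overline{\partial}_{A}\phi=0$ and $\phi\wedge\phi=0$. Its mean curvature is the Hermitian endomorphism
$$K=\ii\Lambda_{\omega}(F_{A}+[\phi,\phi^{\ast}]).$$
For a Hermitian endomorphism $u$ we put $|\D u|^{2}=|\nabla_{A}u|^{2}+2|[\phi,u]|^{2}$. The Yang-Mills-Higgs functional
$$YMH(A,\phi)=\int_{M}\big(|F_{A}+[\phi,\phi^{\ast}]|^{2}+2|\partial_{A}\phi|^{2}\big)\,dV$$
differs from $\|K\|_{L^{2}}^{2}$ by a topological constant. By the K\"ahler identities its gradient flow, the Yang-Mills-Higgs flow, takes the form
\begin{equation}\label{flow}
\frac{\partial A}{\partial t}=(\overline{\partial}_{A}-\partial_{A})K,\qquad \frac{\partial\phi}{\partial t}=[\phi,K].
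\end{equation}
The stationary points, given by $\D K=0$, are the Yang-Mills-Higgs pairs. For every smooth initial pair $(A_{0},\phi_{0})$ the solution exists for all time (\cite{Do}, \cite{Si}, \cite{LZ1}).

The flow is also defined on a reflexive Higgs sheaf $(E,\phi_{0})$. Such a sheaf is locally free outside an analytic set $S$ of complex codimension at least three. One starts from a metric $H_{0}$ which is smooth on a resolution of the sheaf, and obtains a smooth solution of (\ref{flow}) on $M\setminus S$ by the approximation method of Bando and Siu (\cite{BS}, \cite{LZZ1}, \cite{JZ}). This is the solution we mean in the sheaf case. For a bundle, $S$ is empty and $H_{0}$ is arbitrary.

We write $Gr^{HNS}(E,\phi_{0})$ for the direct sum of the stable quotients of a Harder-Narasimhan-Seshadri filtration of the initial Higgs structure. If $\mu_{1}\geq\cdots\geq\mu_{r}$ is its Harder-Narasimhan type (abbr. HN type), we set $\lambda_{a}=2\pi\mu_{a}$ and
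$$\Y(t)=\|K(t)\|_{L^{2}}^{2}-\sum_{a=1}^{r}\lambda_{a}^{2}.$$

Atiyah and Bott \cite{AB}, and Bando and Siu \cite{BS}, predicted that the limit of the flow is the double dual of this graded sheaf. For $\phi=0$ this was proved by Daskalopoulos \cite{Da} on curves, by Daskalopoulos and Wentworth \cite{DW} on surfaces, and by Jacob \cite{Ja} and Sibley \cite{Sib} in every dimension, using the compactness theorem of Hong and Tian \cite{HT}. Sibley and Wentworth \cite{SW} then determined the bubbling set and its multiplicities, and Li, Zhang and Zhang \cite{LZZ2} treated reflexive sheaves. For Higgs bundles the prediction was proved by Wilkin \cite{Wi} on curves and by Li and Zhang (\cite{LZ1}, \cite{LZ2}) in higher dimensions. Recently, Jiang and Zhang \cite{JZ} extended the theorem of \cite{LZ2} to reflexive Higgs sheaves. For non-K\"ahler metrics and for nef and big classes, see \cite{CLZZ} and \cite{Ji}.

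When $n\geq2$, these theorems describe limits along sequences of times and modulo gauge transformations. They do not say whether the path $(A(t),\phi(t))$ itself converges, and they give no rate. Such information usually comes from a \L ojasiewicz-Simon inequality \cite{Sim}, as in the work of R\aa de \cite{Ra}, Wilkin \cite{Wi} and Feehan \cite{Fee}. That inequality holds in a Sobolev neighborhood of a smooth critical point, and a solution which bubbles does not stay in any such neighborhood. Waldron \cite{Wa} proved convergence on four-manifolds when the self-dual curvature is small and the limit is unobstructed. Lam \cite{La}, extending \cite{HKKP}, recently obtained fine asymptotics for semistable bundles whose graded sheaf is locally free. In both of these situations there are no bubbles. We prove convergence, with a rate, without any assumption on stability or on the singularities of the filtration.

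\medskip

{\bf Theorem 1.1.} {\it Let $(A(t),\phi(t))$ be the Yang-Mills-Higgs flow on a Higgs bundle or a reflexive Higgs sheaf $(E,\phi_{0})$ over $(M,\omega)$. There exist a closed set $\Sigma\supset S$ of finite $(2n-4)$-dimensional Hausdorff measure, a smooth Yang-Mills-Higgs pair $(A_{\infty},\phi_{\infty})$ on $(E,H_{0})|_{M\setminus\Sigma}$ and a constant $C$ with the following properties.

(1) For all $t\geq1$ we have $0\leq\Y(t)\leq Ct^{-2}$.

(2) The flow has finite length, and for all $t\geq 1$,
$$\|(A(t)-A_{\infty},\phi(t)-\phi_{\infty})\|_{L^{2}(M)}\leq\int_{t}^{\infty}\|(\partial_{s}A,\partial_{s}\phi)\|_{L^{2}(M)}\,ds\leq Ct^{-1/2}.$$

(3) For every compact $\Omega\subset M\setminus\Sigma$, every $j\geq0$ and every $a<\frac12$,
$$\|(A(t)-A_{\infty},\phi(t)-\phi_{\infty})\|_{C^{j}(\Omega)}=O(t^{-a}).$$
On the other hand, $\sup_{U}|F_{A(t)}|\rightarrow\infty$ for every neighborhood $U$ of a point of $\Sigma\setminus S$. The measures $|F_{A(t)}|^{2}dV$ converge weakly on $M$ as $t\rightarrow\infty$.

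(4) Over $M\setminus\Sigma$ we have $(E,\overline{\partial}_{A_{\infty}},\phi_{\infty})\simeq Gr^{HNS}(E,\phi_{0})^{\ast\ast}$.}

\medskip

Part (4) is deduced from \cite{LZ2} and \cite{JZ}. The convergence and the rates in (1)--(3) are, to our knowledge, new even for the Yang-Mills flow on a K\"ahler surface. They come from an inequality in which the flow plays no role. Let $S$ be an analytic set of complex codimension at least three, possibly empty. We call a smooth Higgs pair over $M\setminus S$ {\it $N$-bounded} if
$$\sup|K|+\sup|\phi|+\|F_{A}\|_{L^{2}}\leq N.$$
This condition holds uniformly along the flow, and it allows the curvature to concentrate.

\medskip

{\bf Theorem 1.2.} {\it There exist a finite set $\mathcal{Z}\subset\mathbb{R}$ and a constant $C$, depending only on $(M,\omega)$, $r$ and $N$, such that every $N$-bounded Higgs pair of rank $r$ satisfies}
\begin{equation}\label{loj}
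\dist\big(\|K\|_{L^{2}}^{2},\mathcal{Z}\big)^{3/4}\leq C\|\D K\|_{L^{2}}.
\end{equation}

\medskip

The exponent $3/4$ is familiar from moment maps in finite dimensions, see \cite{Ne} and \cite[Appendix A]{Wo}. Our last result shows that it is optimal, and that the flow is faster when the HN filtration needs no refinement.

\medskip

{\bf Theorem 1.3.} {\it (1) If the quotients of the HN filtration of $(E,\phi_{0})$ are stable, then the quantities estimated in parts (1)--(3) of Theorem 1.1 decay exponentially.

(2) If $(E,\phi_{0})$ is a semistable Higgs bundle which is not polystable, then for every initial metric
$$\limsup_{t\rightarrow\infty}t^{2}\Y(t)>0,\qquad\limsup_{t\rightarrow\infty}t^{1/2}\int_{t}^{\infty}\|(\partial_{s}A,\partial_{s}\phi)\|_{L^{2}}\,ds>0.$$
In particular, $3/4$ cannot be replaced by a smaller exponent in Theorem 1.2.}

\medskip

For example, (2) applies to a locally free extension $0\rightarrow\mathcal{O}\rightarrow E\rightarrow\mathcal{I}_{p}\rightarrow0$ on $\mathbb{P}^{2}$. Here a bubble must form, since $c_{2}(E)=1$ and the limit is trivial. We do not address the equality of $\Sigma$ with the singular set of the filtration, which is proved in \cite{SW} for bundles with $\phi=0$.

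Let us describe the proof of Theorem 1.2. If $\eta=\|\D K\|_{L^{2}}$ is small, the eigenvalues of $K$ are close to constants in $L^{2}$. Suppose that the $k$-th and $(k+1)$-st constants differ by $g$. If this gap were present at every point, the top $k$ eigenspaces would form a smooth subbundle. The Chern-Weil formula would then show that the sum of the top $k$ constants is $2\pi$ times the degree of an integral class, up to an error $O(\eta^{2}/g^{2})$. Balancing $g$ against $\eta^{2}/g^{2}$ gives the exponent in (\ref{loj}).

The difficulty is that the gap may close near a bubble, and the subbundle need not exist even topologically. We show that its first Chern class still exists, with the same error term (Proposition 3.1). For this we triangulate the region where the spectral projection is not under control, choose the vertices at random, and build an integral cocycle from the phases of parallel transport along the edges. The truncation by maximal functions follows Acerbi and Fusco \cite{AF}, and its version for closed forms is due to Schiffer \cite{Sc}. The choice of a skeleton by averaging is in the spirit of the Federer-Fleming deformation theorem \cite[4.2.9]{Fed}, and the phases are those used to define the topological charge on a lattice \cite{BL}.

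The paper has five more sections. Section 2 collects the known results and the local estimates that we need. In Section 3, we construct the integral class. In Section 4, we prove Theorem 1.2. Theorems 1.1 and 1.3 are proved in Sections 5 and 6.

\section{Preliminaries and local estimates}

We put $m=2n$ and write $F=F_{A}$, $\nabla=\nabla_{A}$, $\Lambda=\Lambda_{\omega}$. The average of a function $f$ over a ball $B$ is denoted by $[f]_{B}$. In Sections 2--4, the positive constants $C,c$ depend only on $(M,\omega)$, $r$ and $N$. We will use the following known facts about the flow.

\medskip

{\bf Theorem 2.1. (\cite[Theorems 1.1, 5.16 and Section 2]{LZ2} for bundles; \cite{JZ} for sheaves)} {\it (1) There is $N$ such that $(A(t),\phi(t))$ is $N$-bounded for all $t\geq1$.

(2) Along some sequence $t_{j}\rightarrow\infty$, the flow converges modulo gauge transformations to a Yang-Mills-Higgs pair, in $C^{\infty}_{loc}$ outside a closed set $\Sigma_{an}$ of Hausdorff codimension at least $4$. This limit extends to a reflexive Higgs sheaf isomorphic to $Gr^{HNS}(E,\phi_{0})^{\ast\ast}$. Its mean curvature has the constant eigenvalues $\lambda_{1},\dots,\lambda_{r}$, and the eigenbundle of $\lambda_{a}$ extends to a polystable Higgs sheaf of slope $\mu_{a}$.}

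\medskip

The $s$-neighborhood of $S$ has volume $O(s^{6})$. Hence there are cut-off functions $\psi_{j}\in C^{\infty}_{0}(M\setminus S)$, increasing to $1$, with $\|d\psi_{j}\|_{L^{2}}+\|\triangle\psi_{j}\|_{L^{1}}\rightarrow0$. In particular, a bounded locally Lipschitz function on $M\setminus S$ with gradient in $L^{2}$ belongs to $W^{1,2}(M)$.

Along the flow we set $\eta(t)=\|\D K(t)\|_{L^{2}}$, so that $\eta^{2}=\|\partial_{t}A\|_{L^{2}}^{2}+2\|\partial_{t}\phi\|_{L^{2}}^{2}$. For every real constant $\lambda$ we have Simpson's identity (\cite[Lemma 6.1]{Si}, \cite[Lemma 2.1]{LZ2})
\begin{equation}\label{boch}
\Big(\frac{\partial}{\partial t}-\triangle\Big)|K-\lambda Id|^{2}=-2|\D K|^{2}.
\end{equation}
Integrating against $\psi_{j}$ and letting $j\rightarrow\infty$, we get
\begin{equation}\label{energy}
\Y(t)-\Y(t')=2\int_{t}^{t'}\eta^{2}ds,\qquad 1\leq t\leq t'.
\end{equation}
We also recall that, for an integrable unitary connection, $\Theta=\tr(F\wedge F)$ satisfies
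\begin{equation}\label{hr}
\Theta\wedge\frac{\omega^{n-2}}{(n-2)!}=(|F|^{2}-|\Lambda F|^{2})\,dV.
\end{equation}

The next lemma is a version of Price's monotonicity formula \cite{Pr} for connections with bounded $\Lambda F$, of the kind used in \cite{UY}. We include a proof which allows for the set $S$.

\medskip

{\bf Lemma 2.2.} {\it For an $N$-bounded Higgs pair, $x\in M$ and $0<s\leq R\leq\operatorname{diam}M$,
\begin{equation}\label{mono}
s^{4-m}\int_{B_{s}(x)}|F|^{2}\leq C\Big(R^{4-m}\int_{B_{R}(x)}|F|^{2}+R^{4}\Big).
\end{equation}
In particular,}
\begin{equation}\label{morrey}
s^{4}\,[\,|F|^{2}]_{B_{s}(x)}\leq C.
\end{equation}

\medskip

{\bf Proof.} There is nothing to prove if $n=2$, so let $n\geq3$. Since $\Theta\in L^{1}(M)$, the current $d\Theta$ is a flat chain of dimension $m-5$. It is supported in $S$. A flat chain of dimension $d$ whose support has zero $\mathcal{H}^{d}$ measure vanishes \cite[4.1.20]{Fed}, so $\Theta$ is closed on $M$.

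Near $x$ write $\omega=\ii\partial\overline{\partial}h$ with $h=|z|^{2}+O(|z|^{3})$, so that $|\partial h|^{2}\leq h(1+C\sqrt{h})$. By (\ref{hr}) on the complex hyperplane $\ker\partial h$,
$$\ii\partial h\wedge\overline{\partial}h\wedge\Theta\wedge\frac{\omega^{n-3}}{(n-3)!}\leq|\partial h|^{2}|F|^{2}dV.$$
For a nonincreasing cut-off function $\chi$, integration by parts in $\int\chi(h)\Theta\wedge\omega^{n-2}$ therefore gives
$$(n-2)\int\chi(h)(|F|^{2}-|\Lambda F|^{2})\leq-\int\chi'(h)\,h(1+C\sqrt{h})|F|^{2}.$$
The function $f(\sigma)=\int_{\{h<\sigma\}}|F|^{2}$ is locally absolutely continuous for small $\sigma>0$, and $\Lambda F$ is bounded. Letting $\chi$ tend to a characteristic function, we obtain
$$(n-2)f(\sigma)\leq\sigma(1+C\sqrt{\sigma})f'(\sigma)+C\sigma^{n}$$
almost everywhere. Thus $(e^{C'\sqrt{\sigma}}\sigma^{2-n}f)'\geq-C''\sigma$. Since $\{h<\sigma\}$ is comparable to a ball of radius $\sqrt{\sigma}$, integration gives (\ref{mono}). \hfill$\Box$

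\medskip

Put $V=1+|F|$ and $Ig(x)=\int_{M}\dist(x,y)^{1-m}g(y)\,dV(y)$. The Fefferman-Phong inequality (\cite{Fef}, \cite{CF}) states that if $1<p\leq m/2$ and a function $W\geq0$ on $\mathbb{R}^{m}$ satisfies $s^{2p}[W^{p}]_{B_{s}}\leq1$ on all balls, then $\int Wf^{2}\leq C(m,p)\int|\nabla f|^{2}$ for $f\in C_{0}^{\infty}$. By density it applies to $f=(-\triangle)^{-1/2}g$ with $g\in L^{2}$. We use it in finitely many charts with $p=2$, which is permitted by (\ref{morrey}). Together with the Cauchy-Schwarz inequality, this gives
\begin{equation}\label{fp}
\int_{B_{s}(x)}V\leq Cs^{m-2},\qquad\int_{M}V\,(Ig)^{2}\leq C\int_{M}g^{2}.
\end{equation}

Finally we need local estimates of a standard type; compare \cite{HT} and \cite[Theorem 2.6]{LZ2}.

\medskip

{\bf Lemma 2.3.} {\it There are $R_{0},\epsilon_{0}>0$ with the following property. Consider an $N$-bounded solution of (\ref{flow}) on $P=\overline{B}_{R}(x)\times[T-R^{2},T]$, where $R\leq R_{0}$ and $\overline{B}_{R}(x)\cap S=\emptyset$.

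(1) If $|F|\leq R^{-2}$ on $P$, then $|\nabla^{j}F|+|\nabla^{j+1}\phi|\leq C_{j}R^{-2-j}$ on $B_{R/2}(x)\times\{T\}$ for all $j\geq0$.

(2) If $s^{4-m}\int_{B_{s}(y)}|F|^{2}\leq\epsilon_{0}$ whenever $B_{s}(y)\times\{t\}\subset P$ and $s\leq R$, then $|F|\leq64R^{-2}$ on $B_{R/2}(x)\times\{T\}$.}

\medskip

{\bf Proof.} (1) Rescale so that $R=1$; the Higgs field remains bounded. In Uhlenbeck's local gauges \cite{Uh}, $A(t)$ is bounded in $W^{1,p}$ for any fixed $p>m$. The equation $\overline{\partial}_{A}\phi=0$ then bounds $\phi$ in $W^{2,p}$, so $\nabla\phi$ is bounded over $B_{3/4}$. By the Bianchi identity and the Weitzenb\"ock formulas, $W=(F,\nabla\phi)$ satisfies an equation of the form
$$(\partial_{t}+\nabla^{\ast}\nabla)W=W\ast W+\phi\ast\nabla W+\phi\ast\phi\ast W+Rm\ast W+\nabla Rm\ast\phi.$$
If $W,\dots,\nabla^{j-1}W$ are bounded, it follows that
$$(\partial_{t}-\triangle)|\nabla^{j}W|^{2}\leq-|\nabla^{j+1}W|^{2}+C_{j}(1+|\nabla^{j}W|^{2}).$$
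The usual Bernstein-Shi induction on shrinking cylinders bounds all $\nabla^{j}W$.

(2) Let $d(y,t)=\min\{R-\dist(x,y),(t-T+R^{2})^{1/2}\}$, and let $(y,t)\in P$ maximize $d^{2}|F|$. Suppose that the maximum exceeds $16$, and put $s=\frac12|F(y,t)|^{-1/2}$. Then $s<d(y,t)/8$, so $|F|\leq s^{-2}$ on $\overline{B}_{s}(y)\times[t-s^{2},t]$. By (1), $|F|\geq s^{-2}/8$ on $B_{cs}(y)$ at time $t$. This contradicts the hypothesis if $\epsilon_{0}$ is small. \hfill$\Box$

\section{Integrality for almost parallel projections}

The following proposition is the main technical result of the paper. It is essential that the error is quadratic in $\nabla u$.

\medskip

{\bf Proposition 3.1.} {\it There is a finite set $\mathcal{C}\subset\mathbb{R}$, depending only on $(M,\omega)$, $r$ and $N$, with the following property. Let $(A,\phi)$ be an $N$-bounded Higgs pair and $1\leq k\leq r$. Let $u$ be a smooth Hermitian endomorphism over $M\setminus S$ with $0\leq u\leq Id$, and let $v\in W^{1,2}(M)$ be nonnegative and continuous on $M\setminus S$. Suppose that $u$ is a projection of rank $k$ wherever $v<1$. Then}
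$$\dist\Big(\int_{M}\tr(u\,\ii\Lambda F),\ \mathcal{C}\Big)\leq C\Q,\qquad\Q=\int_{M}\big(|\nabla u|^{2}+|dv|^{2}+v^{2}\big).$$

\medskip

Consider the real $2$-form $\alpha=\ii\tr(uF)$. The integral in the proposition is $\int_{M}\alpha\wedge\omega^{n-1}/(n-1)!$, and the Bianchi identity gives
\begin{equation}\label{dalpha}
|d\alpha|\leq C|\nabla u||F|.
\end{equation}

We first compare the integral of $\alpha$ over a triangle with a product of three numbers attached to its edges. Let $\sigma(t_{0},t_{1},t_{2})$ be a smooth singular $2$-simplex in $M\setminus S$, with vertices $q_{0},q_{1},q_{2}$. For $\theta,s\in[0,1]$ put $\Gamma(\theta,s)=\sigma(1-\theta,\theta(1-s),\theta s)$, and define
$$\ell=\int_{\partial\sigma}|\nabla u|,\qquad\ell_{s}=\int_{\Gamma(\cdot,s)}|\nabla u|,\qquad y_{s}=\int_{0}^{1}|F(\partial_{\theta}\Gamma,\partial_{s}\Gamma)|\,d\theta,$$
the first two integrals being taken with respect to arc length. Set
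$$R(\sigma)=\ell^{2}+\int_{0}^{1}y_{s}\min\{1,\ell+\ell_{s}\}\,ds,\qquad R'(\sigma)=\ell^{2}+\int_{0}^{1}y_{s}\,ds.$$
If each $u(q_{i})$ is a projection of rank $k$, we choose a unit vector $\xi_{i}$ in the line $\bigwedge^{k}\operatorname{Im}u(q_{i})\subset\bigwedge^{k}E_{q_{i}}$. Let $T_{ij}$ be the parallel transport along the edge from $q_{i}$ to $q_{j}$, and let
\begin{equation}\label{w}
w_{ij}=\langle T_{ij}\xi_{i},\xi_{j}\rangle=\overline{w_{ji}}.
\end{equation}

\medskip

{\bf Lemma 3.2.} {\it There is a constant $C_{1}$, depending only on $r$, such that}
$$\Big|w_{01}w_{12}w_{20}-\exp\Big(\ii\int_{\sigma}\alpha\Big)\Big|\leq C_{1}R(\sigma).$$

\medskip

{\bf Proof.} If $T$ is the parallel transport along a path $\gamma$ from $q_{i}$ to $q_{j}$, then $|Tu(q_{i})T^{-1}-u(q_{j})|\leq\int_{\gamma}|\nabla u|$. Since $\bigwedge^{k}u(q_{i})$ is the orthogonal projection onto $\mathbb{C}\xi_{i}$, the component of $T\xi_{i}$ orthogonal to $\xi_{j}$ satisfies
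\begin{equation}\label{perp}
|(T\xi_{i})^{\perp}|\leq C\min\Big\{1,\int_{\gamma}|\nabla u|\Big\}.
\end{equation}

Trivialize $\Gamma^{\ast}E$ by parallel transport from $q_{0}$ along the curves $\Gamma(\cdot,s)$. On the side $\theta=1$ the connection form is $Y_{s}\,ds$, where $Y_{s}=\int_{0}^{1}F(\partial_{\theta}\Gamma,\partial_{s}\Gamma)d\theta$ is skew-Hermitian. The solution of $T_{s}'=-Y_{s}T_{s}$, $T_{0}=Id$, is the holonomy of the loop which follows $\partial\sigma$ from $q_{0}$ to $\Gamma(1,s)$ and returns along $\Gamma(\cdot,s)$. Put $z(s)=\langle T_{s}\xi_{0},\xi_{0}\rangle$ and $P=u(q_{0})$. The component of $Y_{s}\xi_{0}$ along $\xi_{0}$ is $\tr(PY_{s})\xi_{0}$. Hence, by (\ref{perp}),
$$z'(s)=\langle T_{s}\xi_{0},Y_{s}\xi_{0}\rangle=-\tr(PY_{s})z(s)+O\big(y_{s}\min\{1,\ell+\ell_{s}\}\big).$$
In our trivialization $|u(\Gamma(\theta,s))-P|\leq C\min\{1,\ell_{s}\}$, so
$$-\int_{0}^{1}\tr(PY_{s})ds=\ii\int_{\sigma}\alpha+O(R(\sigma)).$$
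Since $\tr(PY_{s})$ is imaginary, we conclude that $z(1)=\exp(\ii\int_{\sigma}\alpha)+O(R(\sigma))$.

Finally, write $T_{0i}\xi_{0}=w_{0i}\xi_{i}+\zeta_{i}$ with $\zeta_{i}\perp\xi_{i}$, for $i=1,2$. Expanding $z(1)=\langle T_{12}T_{01}\xi_{0},T_{02}\xi_{0}\rangle$, we get
$$z(1)=w_{01}w_{12}w_{20}+w_{01}\langle T_{12}\xi_{1},\zeta_{2}\rangle+w_{20}\langle\zeta_{1},T_{21}\xi_{2}\rangle+\langle T_{12}\zeta_{1},\zeta_{2}\rangle.$$
By (\ref{perp}), each of the last three terms is $O(\ell^{2})$. \hfill$\Box$

\medskip

{\bf Proof of Proposition 3.1.} The set $\mathcal{C}$ will contain $0$, and the integral is bounded, so we may assume that $\Q<\Q_{0}$ for a small constant $\Q_{0}\leq1$. Replacing $v$ by $v+1-\psi_{j}$, and letting $j\rightarrow\infty$ at the end, we may also assume that $v\geq1$ near $S$. We use a number $\epsilon\in(0,\frac14)$, which will be fixed in Step 3 in terms of $(M,\omega)$, $r$ and $N$. Until then, dependence on $\epsilon$ is indicated by a subscript. The constant $\Q_{0}$ is chosen after $\epsilon$.

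\medskip

{\it Step 1. The exceptional set.} Define
$$\MM(x)=\sup_{0<s\leq\operatorname{diam}M}\Big(s^{2}[\,|\nabla u|^{2}]_{B_{s}(x)}+[v]_{B_{s}(x)}\Big).$$
For $x\notin S$ the expression in parentheses extends continuously in $(x,s)$ to $s=0$. Thus $\MM$ is continuous on $M\setminus S$, and $\MM\geq1$ near $S$. The set $Z=\{\MM\geq\epsilon\}$ is closed, and $G=\{\MM\leq2\epsilon\}$ is a compact subset of $M\setminus S$. We claim that
\begin{equation}\label{bad}
\int_{Z}(1+|F|)\leq C_{\epsilon}\Q.
\end{equation}
Every $x\in Z$ is the center of a ball on which one of the two terms in $\MM$ exceeds $\epsilon/3$. By Vitali's lemma, the points for which this is the first term are covered by balls $B_{5s_{j}}$, where the $B_{s_{j}}$ are disjoint and $s_{j}^{m-2}\leq C_{\epsilon}\int_{B_{s_{j}}}|\nabla u|^{2}$. The first inequality in (\ref{fp}) bounds their contribution to (\ref{bad}). For the other points, let $g=|dv|+v$. We have $v\leq CIg$ almost everywhere, and $[\dist(\cdot,y)^{1-m}]_{B_{s}(x)}\leq C\dist(x,y)^{1-m}$. Hence $[v]_{B_{s}(x)}\leq CIg(x)$, and these points lie in $\{Ig\geq c\epsilon\}$. The second inequality in (\ref{fp}) completes the proof of (\ref{bad}).

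\medskip

{\it Step 2. A covering.} Embed $M$ isometrically in some $\mathbb{R}^{D}$, and let $\varpi$ be the nearest point projection of a tubular neighborhood onto $M$. For small $\tau>0$ put
$$\rho(x)=\max\{\tau,\tfrac{1}{100}\dist(x,G)\}.$$
By (\ref{bad}), $M\setminus G$ has small volume if $\Q_{0}$ is small. So we can assume that $\rho$ is everywhere as small as we like in terms of the geometry of $M$.

Choose a maximal family of disjoint balls $B_{\rho_{i}/4}(x_{i})$, where $\rho_{i}=\rho(x_{i})$, and put $B_{i}=B_{\rho_{i}}(x_{i})$ and $B_{i}^{\ast}=B_{12\rho_{i}}(x_{i})$. The family is finite. Since $\rho$ is $\frac{1}{100}$-Lipschitz, the balls $B_{2\rho_{i}/3}(x_{i})$ cover $M$, two balls $B_{i}^{\ast}$ which meet have radii within a factor $2$, and each $B_{i}^{\ast}$ meets at most $C$ others. Take a smooth partition of unity $\chi_{i}$ subordinate to $\{B_{i}\}$ with $|d\chi_{i}|\leq C/\rho_{i}$. Note that
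\begin{equation}\label{alt}
\rho_{i}=\tau\quad\text{or}\quad B_{i}^{\ast}\cap G=\emptyset.
\end{equation}
In either case $B_{i}^{\ast}$ lies in a ball of radius $112\rho_{i}$ centered in $G$. Together with (\ref{morrey}), this gives
\begin{equation}\label{small}
\rho_{i}^{2}[\,|\nabla u|^{2}]_{B_{i}^{\ast}}+[v]_{B_{i}^{\ast}}\leq C\epsilon,\qquad\rho_{i}^{4}[\,|F|^{2}]_{B_{i}^{\ast}}\leq C.
\end{equation}

\medskip

{\it Step 3. Choice of the vertices.} Let $\mathcal{N}$ be the nerve of $\{B_{i}\}$. Choose points $p_{i}$ independently, $p_{i}$ being uniformly distributed in the ball of $\mathbb{R}^{D}$ with center $x_{i}$ and radius $\rho_{i}$. Put $q_{i}=\varpi(p_{i})$. For a simplex $J=(i_{0}<\cdots<i_{d})$ of $\mathcal{N}$ with $d\leq3$, define
$$\sigma_{J}(t_{0},\dots,t_{d})=\varpi(t_{0}p_{i_{0}}+\cdots+t_{d}p_{i_{d}}).$$
These singular simplices are compatible with passage to faces.

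Write $i=i_{0}$. The affine simplex lies within distance $5\rho_{i}$ of $x_{i}$, so $\sigma_{J}$ takes values in $B_{i}^{\ast}$ and $|d\sigma_{J}|\leq C\rho_{i}$. For fixed $t$, some $t_{a}$ is at least $\frac14$. Conditionally on the vertices other than $p_{i_{a}}$, the point $\sum_{b}t_{b}p_{i_{b}}$ is uniformly distributed in a Euclidean ball of radius at least $\rho_{i}/8$. Consequently, for every function $f\geq0$ the expectation satisfies
\begin{equation}\label{dens}
\mathbb{E}\,f(\sigma_{J}(t))\leq C[f]_{B_{i}^{\ast}}.
\end{equation}
Applying this to the points of an $s$-net in the standard simplex, and to the characteristic function of the $Cs$-neighborhood of $S$, we see that $\sigma_{J}$ meets $S$ with probability $O(s^{-3}s^{6})$ as $s\rightarrow0$. So almost surely no $\sigma_{J}$ meets $S$.

For a triangle $J$, (\ref{small}), (\ref{dens}) and Jensen's inequality give $\mathbb{E}(\ell^{2}+\ell_{s}^{2})\leq C\epsilon$ and $\mathbb{E}y_{s}^{2}\leq C$. Using the Cauchy-Schwarz inequality for $R$, and (\ref{dens}) directly for $R'$, we get
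\begin{equation}\label{exp}
\mathbb{E}R(\sigma_{J})\leq C\epsilon^{1/2},\qquad\mathbb{E}R'(\sigma_{J})\leq C\rho_{i}^{2}[\,|\nabla u|^{2}+|F|\,]_{B_{i}^{\ast}}.
\end{equation}
For a tetrahedron $J$, (\ref{dalpha}) gives in the same way $\mathbb{E}|\int_{\sigma_{J}}d\alpha|\leq C\epsilon^{1/2}$. By Markov's inequality, each of the following conditions fails with probability at most $C\epsilon^{1/4}$:

\smallskip

(a) $v(q_{i})<1$, for a vertex $i$;

(b) $R(\sigma_{J})\leq\epsilon^{1/4}$ and $R'(\sigma_{J})\leq\epsilon^{-1/4}\,\mathbb{E}R'(\sigma_{J})$, for a triangle $J$;

(c) $|\int_{\sigma_{J}}d\alpha|\leq1$, for a tetrahedron $J$.

\smallskip

Each condition involves at most four of the points $p_{i}$, and each point enters at most $C$ conditions. The Lov\'asz local lemma \cite[Corollary 5.1.2]{AS} states that finitely many events of probability at most $p$, each mutually independent of all but at most $d$ of the others, are avoided simultaneously with positive probability if $3p(d+1)\leq1$. We now fix $\epsilon$ so small that this lemma applies and $C_{1}\epsilon^{1/4}\leq\frac{1}{10}$. For each $\tau$ we then fix points $p_{i}$ for which all the conditions hold and all the simplices avoid $S$.

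\medskip

{\it Step 4. The integral class.} By (a), each $u(q_{i})$ is a projection of rank $k$. Choose the vectors $\xi_{i}$, and write the numbers (\ref{w}) as $w_{ij}=|w_{ij}|e^{\ii\vartheta_{ij}}$, where $\vartheta$ is a real $1$-cochain on $\mathcal{N}$. Let $a$ be the real $2$-cochain $a_{J}=\int_{\sigma_{J}}\alpha$, and let $\delta$ denote the coboundary operator. By Lemma 3.2 and (b), there is a real $2$-cochain $b$ such that
\begin{equation}\label{b}
b\equiv\delta\vartheta\pmod{2\pi},\qquad|b_{J}-a_{J}|\leq2C_{1}R(\sigma_{J})\leq\tfrac15.
\end{equation}
The cochain $\delta b$ takes values in $2\pi\mathbb{Z}$. By Stokes' theorem and (c), $|\delta b|\leq1+\frac45<2\pi$. Hence $\delta b=0$. By (\ref{b}), the cocycle $b$ takes values in $2\pi\mathbb{Z}$ on integral cycles.

Extend $b$ to an alternating function of three indices, and put
$$\beta_{\tau}=\sum_{i,j,l}b_{ijl}\,\chi_{i}\,d\chi_{j}\wedge d\chi_{l}.$$
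This is the pull-back of the Whitney form of $b$ under the map $M\rightarrow|\mathcal{N}|$ with barycentric coordinates $\chi_{i}$. So it is a smooth closed form with periods in $2\pi\mathbb{Z}$. We have $|b_{J}|\leq|a_{J}|+CR(\sigma_{J})\leq CR'(\sigma_{J})$. Thus (b) and (\ref{exp}) give
\begin{equation}\label{beta}
|\beta_{\tau}(x)|\leq C\sum_{i:\,x\in B_{i}}[\,|\nabla u|^{2}+|F|\,]_{B_{i}^{\ast}}.
\end{equation}
In particular $\|\beta_{\tau}\|_{L^{1}}\leq C$. Pairing with harmonic forms, we see that the class of $\beta_{\tau}$ lies in a fixed ball of $H^{2}(M,\mathbb{R})$ about the origin. This ball contains only finitely many classes with periods in $2\pi\mathbb{Z}$. We let $\mathcal{C}$ be the set of their pairings with $\omega^{n-1}/(n-1)!$. It remains to prove that
\begin{equation}\label{goal}
\limsup_{\tau\rightarrow0}\Big|\int_{M}(\beta_{\tau}-\alpha)\wedge\omega^{n-1}\Big|\leq C\Q.
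\end{equation}

\medskip

{\it Step 5. Comparison with $\alpha$.} Fix a smooth function $0\leq\zeta\leq1$, independent of $\tau$, which equals $1$ on $\{\MM\leq\epsilon\}$ and has compact support in the open set $\{\MM<2\epsilon\}$. Then $1-\zeta$ vanishes outside $Z$. If $B_{i}$ meets $Z$, then by (\ref{alt}) the ball $B_{i}^{\ast}$ lies in the $13\tau$-neighborhood of $Z$. Since $Z$ is closed, (\ref{beta}) and (\ref{bad}) imply
\begin{equation}\label{out}
\limsup_{\tau\rightarrow0}\int_{M}(1-\zeta)(|\beta_{\tau}|+|\alpha|)\leq C\int_{Z}(|\nabla u|^{2}+|F|)\leq C\Q.
\end{equation}

Now let $x\in G$. All the balls $B_{i}$ containing $x$ have radius $\tau$. In the rest of the proof, the terms $O(\cdot)$ may depend on the smooth data $A,u$ near $G$, but not on $x$ or $\tau$. Put $\tilde{\alpha}=\varpi^{\ast}\alpha$. If $x\in B_{i}\cap B_{j}\cap B_{l}$, then
$$a_{ijl}=\tfrac12\tilde{\alpha}_{x}(p_{j}-p_{i},p_{l}-p_{i})+O(\tau^{3}),\qquad|b_{ijl}-a_{ijl}|\leq C\tau^{2}|\nabla u|^{2}(x)+O(\tau^{3}),$$
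where the second estimate comes from (\ref{b}) and the definition of $R$. Consider the map $\Phi_{\tau}=\sum\chi_{i}p_{i}:M\rightarrow\mathbb{R}^{D}$. Using $\sum\chi_{i}=1$ and $\sum d\chi_{i}=0$, we obtain on $G$
\begin{equation}\label{in}
|\beta_{\tau}-\Phi_{\tau}^{\ast}\tilde{\alpha}|\leq C|\nabla u|^{2}+O(\tau).
\end{equation}
On $G$ the maps $\Phi_{\tau}$ have bounded derivatives and converge uniformly to the inclusion. Their components satisfy $d\Phi_{\tau}^{a}\wedge d\Phi_{\tau}^{b}=d(\Phi_{\tau}^{a}d\Phi_{\tau}^{b})$, so these bounded forms converge weakly in the interior of $G$. Therefore
$$\int_{M}\zeta\,\Phi_{\tau}^{\ast}\tilde{\alpha}\wedge\omega^{n-1}\rightarrow\int_{M}\zeta\,\alpha\wedge\omega^{n-1}.$$
Together with (\ref{out}) and (\ref{in}), this proves (\ref{goal}). \hfill$\Box$

\section{The gradient inequality}

Let $(A,\phi)$ be an $N$-bounded Higgs pair with $\eta=\|\D K\|_{L^{2}}<\infty$. Let $\kappa_{1}\geq\cdots\geq\kappa_{r}$ be the eigenvalues of $K$, and put
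$$\bk_{a}=\int_{M}\kappa_{a},\qquad g_{k}=\bk_{k}-\bk_{k+1}\geq0.$$
The $\kappa_{a}$ are bounded and locally Lipschitz on $M\setminus S$, with $|d\kappa_{a}|\leq|\nabla K|$. By the Poincar\'e inequality,
\begin{equation}\label{poin}
\|\kappa_{a}-\bk_{a}\|_{W^{1,2}}\leq C\eta.
\end{equation}

\medskip

{\bf Lemma 4.1.} {\it We have $\bk_{1}+\cdots+\bk_{r}\in\mathcal{C}$. If $k<r$ and $g_{k}>0$, then}
$$\dist(\bk_{1}+\cdots+\bk_{k},\mathcal{C})\leq C\eta^{2}g_{k}^{-2}.$$

\medskip

{\bf Proof.} The first statement is Proposition 3.1 with $u=Id$ and $v=0$. For the second, take a smooth nondecreasing function $f$ which is $0$ on $(-\infty,\bk_{k+1}+g_{k}/4]$, is $1$ on $[\bk_{k}-g_{k}/4,\infty)$, and satisfies $f'\leq4/g_{k}$. Put
\begin{equation}\label{uv}
u=f(K),\qquad v=4g_{k}^{-1}\max_{a}|\kappa_{a}-\bk_{a}|.
\end{equation}
Where $v<1$, $u$ is the projection onto the eigenspaces of $\kappa_{1},\dots,\kappa_{k}$. In an eigenbasis of $K$, the entries of $\nabla u$ and $[\phi,u]$ are those of $\nabla K$ and $[\phi,K]$ multiplied by difference quotients or derivatives of $f$. So, by (\ref{poin}),
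\begin{equation}\label{uvest}
\|\D u\|_{L^{2}}+\|v\|_{W^{1,2}}\leq C\eta/g_{k}.
\end{equation}
For an orthogonal projection $P$ and any endomorphism $X$,
$$|\tr(P[X,X^{\ast}])|=\big||PXP^{\perp}|^{2}-|P^{\perp}XP|^{2}\big|\leq|[X,P]|^{2}.$$
We apply this to the components of $\phi$ where $v<1$, and use the bounds on $K$ and $\phi$ where $v\geq1$. This gives, everywhere on $M\setminus S$,
$$|\kappa_{1}+\cdots+\kappa_{k}-\tr(u\,\ii\Lambda F)|\leq C(|[\phi,u]|^{2}+v^{2}).$$
The lemma follows from (\ref{uvest}) and Proposition 3.1. \hfill$\Box$

\medskip

{\bf Proposition 4.2.} {\it There is a finite set $\mathcal{V}\subset\mathbb{R}^{r}$, depending only on $(M,\omega)$, $r$ and $N$, such that for every pair as above some $\nu\in\mathcal{V}$ satisfies
\begin{equation}\label{nu1}
|\bk-\nu|\leq C\eta^{2/3}
\end{equation}
and}
\begin{equation}\label{nu2}
\big|\|K\|_{L^{2}}^{2}-|\nu|^{2}\big|\leq C\Big(\eta^{2}+\sum_{k:\,\nu_{k}=\nu_{k+1}}g_{k}^{2}\Big).
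\end{equation}

\medskip

{\bf Proof.} Since $K$ is bounded, we may assume that $\eta$ is small. Let $\mathcal{J}$ consist of $0$, $r$ and the indices $k$ with $g_{k}>\eta^{2/3}$. For $k\in\mathcal{J}$, let $c_{k}$ be a point of $\mathcal{C}$ nearest to $\bk_{1}+\cdots+\bk_{k}$. By Lemma 4.1 the difference is at most $C\eta^{2/3}$, and it is zero for $k=0,r$. For consecutive elements $k'<k$ of $\mathcal{J}$, define
$$\nu_{a}=\frac{c_{k}-c_{k'}}{k-k'},\qquad k'<a\leq k.$$
The vectors obtained in this way lie in a finite set $\mathcal{V}$ determined by $\mathcal{C}$ and $r$. The numbers $\bk_{a}$ with $k'<a\leq k$ differ by at most $r\eta^{2/3}$, so (\ref{nu1}) holds.

Suppose that $\nu_{k}\neq\nu_{k+1}$. Then $k\in\mathcal{J}$, and $|\nu_{k}-\nu_{k+1}|\geq c$ because $\mathcal{V}$ is finite. For small $\eta$, (\ref{nu1}) gives $g_{k}\geq c/2$. Lemma 4.1 now yields the better estimate
\begin{equation}\label{partial}
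\Big|\sum_{a\leq k}(\bk_{a}-\nu_{a})\Big|=\Big|\sum_{a\leq k}\bk_{a}-c_{k}\Big|\leq C\eta^{2}.
\end{equation}
Hence, on each maximal interval of indices where $\nu_{a}$ is constant, the sum of the numbers $\bk_{a}-\nu_{a}$ is $O(\eta^{2})$. It follows that
$$|\nu\cdot(\bk-\nu)|\leq C\eta^{2},\qquad|\bk-\nu|\leq C\Big(\eta^{2}+\sum_{k:\,\nu_{k}=\nu_{k+1}}g_{k}\Big).$$
Inserting these estimates and (\ref{poin}) in the identity
$$\|K\|_{L^{2}}^{2}-|\nu|^{2}=2\nu\cdot(\bk-\nu)+|\bk-\nu|^{2}+\sum_{a}\|\kappa_{a}-\bk_{a}\|_{L^{2}}^{2},$$
we obtain (\ref{nu2}). \hfill$\Box$

\medskip

{\bf Proof of Theorem 1.2.} Let $\mathcal{Z}=\{|\nu|^{2}:\nu\in\mathcal{V}\}$. We may assume that $\eta\leq1$. If $\nu_{k}=\nu_{k+1}$, then $g_{k}\leq C\eta^{2/3}$ by (\ref{nu1}). So the right hand side of (\ref{nu2}) is at most $C\eta^{4/3}$. \hfill$\Box$

\section{Proof of Theorem 1.1}

From now on, constants may depend on the solution.

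\medskip

{\it Step 1. Decay of the energy and finite length.} By (\ref{energy}), Theorem 2.1 and bounded convergence, $\Y(t)$ decreases to $0$. By (\ref{energy}) again, $\eta\rightarrow0$ along some sequence of times, so Theorem 1.2 shows that $\sum\lambda_{a}^{2}\in\mathcal{Z}$. Since $\mathcal{Z}$ is finite, this is the point of $\mathcal{Z}$ nearest to $\|K(t)\|_{L^{2}}^{2}$ for all $t$ beyond some $T$. Thus
\begin{equation}\label{lojflow}
\Y(t)^{3/4}\leq C\eta(t),\qquad t\geq T.
\end{equation}
If $\Y$ vanishes at some time, the solution is stationary from then on. Otherwise (\ref{energy}) and (\ref{lojflow}) give, for almost every $t\geq T$,
$$(\Y^{-1/2})'=\Y^{-3/2}\eta^{2}\geq c,\qquad-(\Y^{1/4})'=\tfrac12\Y^{-3/4}\eta^{2}\geq c\eta.$$
Since $\eta\in L^{2}(1,T)$, in both cases we obtain
\begin{equation}\label{rates}
\Y(t)\leq Ct^{-2},\qquad\int_{t}^{\infty}\eta\,ds\leq Ct^{-1/2},\qquad t\geq1.
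\end{equation}
So $(A(t)-A(1),\phi(t))$ converges in $L^{2}(M)$. This defines $(A_{\infty},\phi_{\infty})$ and proves (1) and (2).

\medskip

{\it Step 2. The bubbling set.} Let $M\setminus\Sigma$ be the open set of points of $M\setminus S$ having a neighborhood on which $|F_{A(t)}|$ is bounded uniformly for $t\geq1$. On $M\setminus S$ we have the transgression formula
\begin{equation}\label{trans}
\Theta(t')-\Theta(t)=2\,d\int_{t}^{t'}\tr(\partial_{s}A\wedge F)\,ds.
\end{equation}
By (\ref{rates}), the form under $d$ has $L^{1}$ norm at most $Ct^{-1/2}$ for $t'\geq t$. As a current on $M$, the difference of the two sides is a flat chain of dimension $m-4$ supported in $S$, so it vanishes as in Lemma 2.2. By (\ref{hr}), the limit
\begin{equation}\label{meas}
\lim_{t\rightarrow\infty}\int_{M}\chi\,(|F_{A(t)}|^{2}-|\Lambda F_{A(t)}|^{2})
\end{equation}
therefore exists for every $\chi\in C^{\infty}(M)$. Since $\Lambda F$ is bounded, a cut-off function gives
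$$\limsup_{t\rightarrow\infty}\int_{B_{2R}(x)}|F_{A(t)}|^{2}\leq\liminf_{t\rightarrow\infty}\int_{B_{4R}(x)}|F_{A(t)}|^{2}+CR^{m}.$$
Let $x\notin S$, and suppose that the lower limit on the right is less than $\epsilon_{1}R^{m-4}$, where $\epsilon_{1}$ and $R$ are small. By (\ref{mono}), the hypothesis of Lemma 2.3 (2) then holds for all large times, and so $x\notin\Sigma$. Hence there is $\epsilon_{1}>0$ such that every $x\in\Sigma\setminus S$ satisfies
\begin{equation}\label{lower}
\liminf_{t\rightarrow\infty}\int_{B_{4R}(x)}|F_{A(t)}|^{2}\geq\epsilon_{1}R^{m-4}\quad\text{for all sufficiently small }R.
\end{equation}
For disjoint balls $B_{4R_{j}}(x_{j})$ satisfying (\ref{lower}), Fatou's lemma gives $\sum R_{j}^{m-4}\leq N^{2}/\epsilon_{1}$. By Vitali's lemma, $\mathcal{H}^{m-4}(\Sigma)<\infty$. Moreover, (\ref{lower}) implies $\liminf_{t}\sup_{B_{4R}(x)}|F_{A(t)}|\geq cR^{-2}$. Letting $R\rightarrow0$, we obtain the blow-up statement in (3).

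\medskip

{\it Step 3. Smooth convergence.} Let $\Omega\subset M\setminus\Sigma$ be compact, and put $X=(\partial_{t}A,\partial_{t}\phi)$. By Lemma 2.3 (1), all covariant derivatives of $F$, $\phi$ and $X$ are bounded near $\Omega$, uniformly for $t\geq2$. In radial gauges on balls of a fixed size, $A(t)$ is then bounded in every $C^{j}$. The Gagliardo-Nirenberg inequality in these gauges gives the gauge invariant estimate
\begin{equation}\label{interp}
\sup_{\Omega}|\nabla_{A(t)}^{j}X|\leq C(\Omega,j,\theta)\,\eta(t)^{1-\theta},\qquad0<\theta<\tfrac13.
\end{equation}
By H\"older's inequality and (\ref{rates}), $\int_{t}^{2t}\eta^{1-\theta}\leq Ct^{\theta}t^{-(1-\theta)/2}$. Summing over dyadic intervals, we get
\begin{equation}\label{sum}
\int_{t}^{\infty}\sup_{\Omega}|\nabla_{A(s)}^{j}X|\,ds\leq Ct^{-(1-3\theta)/2}.
\end{equation}
The case $j=0$ shows that the pair converges in $C^{0}(\Omega)$ at this rate. If $A(t)-A(1)$ is bounded in $C^{j-1}(\Omega)$, then the derivatives of $X$ of order at most $j$ with respect to the fixed connection $A(1)$ are bounded by $C\sum_{i\leq j}|\nabla_{A(t)}^{i}X|$. So (\ref{sum}) gives convergence in $C^{j}(\Omega)$, at the same rate, by induction on $j$. As $\theta$ is arbitrary, this proves the estimate in (3).

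The limit is a smooth Higgs pair on $M\setminus\Sigma$. It satisfies $\D K_{\infty}=0$, because $\liminf\eta=0$. The functions $|\Lambda F_{A(t)}|^{2}$ converge boundedly almost everywhere, and the measures $|F_{A(t)}|^{2}dV$ have bounded mass. So (\ref{meas}) shows that these measures converge weakly, which completes the proof of (3).

\medskip

{\it Step 4. Identification of the limit.} Let $U_{j}$ be the gauge transformations in Theorem 2.1 (2). Outside $\Sigma\cup\Sigma_{an}$, both $A(t_{j})$ and $U_{j}(A(t_{j}))$ converge in $C^{\infty}_{loc}$. Since the $U_{j}$ are unitary, the transformation law for connections bounds them in $C^{\infty}_{loc}$. A subsequence converges to an isometry which identifies $(A_{\infty},\phi_{\infty})$ with the limit in Theorem 2.1. This gives the isomorphism in (4) outside $\Sigma\cup\Sigma_{an}$.

Holomorphic functions extend across closed sets of zero $\mathcal{H}^{2n-2}$ measure \cite{Sh}. The same is true for sections of a reflexive sheaf, since locally it is the kernel of a map of free sheaves. Therefore the isomorphism and its inverse extend over $M\setminus\Sigma$. \hfill$\Box$

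\medskip

Theorem 1.1 also gives a rate for the approximate critical Hermitian structures of \cite{DW} and \cite{LZ2}. For a Higgs bundle, let $\pi_{1},\dots,\pi_{l}=Id$ be the orthogonal projections onto the terms $E_{i}$ of the HN filtration of $(E,\overline{\partial}_{A(t)},\phi(t))$. Put $\pi_{0}=0$ and $\Psi(t)=2\pi\sum_{i}\mu(E_{i}/E_{i-1})(\pi_{i}-\pi_{i-1})$.

\medskip

{\bf Corollary 5.1.} {\it On a Higgs bundle, $\|K(t)-\Psi(t)\|_{L^{2}}\leq Ct^{-1}$ for $t\geq1$.}

\medskip

{\bf Proof.} Let $E'$ be a saturated Higgs subsheaf with orthogonal projection $\pi'$, and let $D''=\overline{\partial}+\phi$. Then $\pi'\in W^{1,2}$, and the Chern-Weil formula \cite[Lemma 3.2]{Si} reads
\begin{equation}\label{cw}
\int_{M}\tr(K\pi')=2\pi\deg E'+\|D''\pi'\|_{L^{2}}^{2}.
\end{equation}
The endomorphism $\Psi$ is a multiple of $Id$ plus a positive combination of $\pi_{1},\dots,\pi_{l-1}$. So (\ref{cw}) gives $\int_{M}\tr(K\Psi)\geq\sum\lambda_{a}^{2}=\|\Psi\|_{L^{2}}^{2}$. Hence $\|K-\Psi\|_{L^{2}}^{2}\leq\Y(t)$. \hfill$\Box$

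\section{Proof of Theorem 1.3}

(1) We use the notation of Section 4 at time $t$. We claim that if $\lambda_{k}=\lambda_{k+1}$, then
\begin{equation}\label{gap}
g_{k}(t)\leq C\eta(t)\quad\text{for all large }t.
\end{equation}
Otherwise there are $t_{j}\rightarrow\infty$ with $g_{k}(t_{j})>j\eta(t_{j})$. Define $u_{j}$ and $v_{j}$ by (\ref{uv}) at time $t_{j}$. By (\ref{uvest}), $\|\D u_{j}\|_{L^{2}}+\|v_{j}\|_{L^{2}}\rightarrow0$. Since the flow converges smoothly outside $\Sigma$, the $u_{j}$ are bounded in $W^{1,2}_{loc}(M\setminus\Sigma)$. After passing to a subsequence, $v_{j}\rightarrow0$ and $u_{j}\rightarrow P$ almost everywhere, where $P$ is an $A_{\infty}$-parallel projection of rank $k$ such that
$$[\phi_{\infty},P]=0,\qquad[K_{\infty},P]=0,\qquad\tr(PK_{\infty})=\lambda_{1}+\cdots+\lambda_{k}.$$
Thus $P$ is the identity on the eigenbundles with eigenvalue greater than $\lambda_{k}$, and zero on those with smaller eigenvalue. Since $\lambda_{k}=\lambda_{k+1}$, its restriction to the eigenbundle of $\lambda_{k}$ is neither $0$ nor $Id$.

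By Theorem 2.1, the reflexive extensions of the eigenbundles are the HN quotients of $Gr^{HNS}(E,\phi_{0})^{\ast\ast}$. Under our assumption these are the double duals of the HN quotients of $(E,\phi_{0})$, so they are stable. But $P$ extends across $\Sigma\cup\Sigma_{an}$ as in Step 4 above, and splits one of them. This contradiction proves (\ref{gap}).

By Theorem 1.1, $\bk(t)\rightarrow\vec{\lambda}=(\lambda_{1},\dots,\lambda_{r})$. Since $\liminf\eta=0$ and $\mathcal{V}$ is finite, (\ref{nu1}) shows that $\vec{\lambda}\in\mathcal{V}$, and that $\nu=\vec{\lambda}$ whenever $t$ is large and $\eta(t)$ is below a fixed constant. At such times (\ref{nu2}) and (\ref{gap}) give $\Y\leq C\eta^{2}$. At the other large times this inequality is trivial, as $\Y$ is bounded. By (\ref{energy}), $\Y'\leq-c\Y$ almost everywhere for large $t$, so $\Y$ decays exponentially. So does $\int_{t}^{t+1}\eta\leq\Y(t)^{1/2}$. Summing over unit intervals and using (\ref{interp}), we obtain the remaining assertions.

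\medskip

(2) Now all the $\lambda_{a}$ are equal to one number $\lambda$, and $\Y=\|K-\lambda Id\|_{L^{2}}^{2}$. There is a saturated Higgs subsheaf $E'\subset E$ with $\mu(E')=\mu(E)$ which is not a direct summand, since otherwise $E$ would be polystable by induction on the rank.

We work with the fixed Higgs structure $D''=\overline{\partial}_{A_{0}}+\phi_{0}$. By \cite[Proposition 2.2]{LZ2}, the flow is gauge equivalent to Donaldson's flow of metrics $H^{-1}\partial_{t}H=-2(K_{H}-\lambda Id)$. Hence
$$e^{-d(t)}H_{0}\leq H(t)\leq e^{d(t)}H_{0},\qquad d(t)=2\int_{0}^{t}\sup_{M}|K-\lambda Id|\,ds.$$

Let $\mathcal{A}$ be the set of $p\in L^{2}(End(E))$ such that, almost everywhere, $p$ takes values in $E'$ and is the identity on $E'$. It is a closed affine subspace. It does not meet the finite dimensional space $\ker D''$, because $E'$ is not a direct summand. So the $L^{2}(H_{0})$ distance between $\mathcal{A}$ and $\ker D''$ is positive. By the spectral gap of $(D'')^{\ast}D''$, there is $c>0$ such that $\|D''p\|^{2}_{L^{2}(H_{0})}\geq c$ for all $p\in\mathcal{A}\cap W^{1,2}$.

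We apply this to the $H(t)$-orthogonal projection $\pi'(t)$ onto $E'$. By (\ref{cw}) and (\ref{rates}),
$$ce^{-2d(t)}\leq\|D''\pi'(t)\|_{L^{2}(H(t))}^{2}=\int_{M}\tr\big((K_{H(t)}-\lambda Id)\pi'(t)\big)\leq C\Y(t)^{1/2}\leq Ct^{-1}.$$
Thus $d(t)\geq\frac12\log t-C$. On the other hand, (\ref{boch}) and the boundedness of the heat kernel at time one give $\sup_{M}|K(s+1)-\lambda Id|\leq C\Y(s)^{1/2}$. Therefore
$$\int_{1}^{t}\Y(s)^{1/2}ds\geq c\log t-C,$$
and $\Y(t)$ is not $o(t^{-2})$. By (\ref{lojflow}), $\int_{t}^{2t}\eta\geq ct\,\Y(2t)^{3/4}$ for large $t$, so $\int_{t}^{\infty}\eta$ is not $o(t^{-1/2})$.

Finally, suppose that (\ref{loj}) held with an exponent $\gamma<\frac34$. Since the distance in (\ref{loj}) is bounded, we may assume $\gamma>\frac12$. Step 1 of Section 5 would then give $\Y(t)=O(t^{-1/(2\gamma-1)})=o(t^{-2})$, a contradiction. \hfill$\Box$

\end{document}
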